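# The rational homology of Aut(Fₙ) and Out(Fₙ) vanishes below degree n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H_i(\mathrm{Aut}(F_n);\mathbb Q)=H_i(\mathrm{Out}(F_n);\mathbb Q)=0$ for $0<i<n$. The best previous range, $0<i\le \frac45n-1$, rests on a 1998 theorem of Hatcher and Vogtmann. More generally, the $p$-th homology with coefficients in $H_1(F_n;\mathbb Q)^{\otimes q}$ vanishes for $0<2p+q<2n$, and this inequality is sharp for every $n$.

## 1. Introduction

All vector spaces are rational. Write $A_n=\mathrm{Aut}(F_n)$ and $H=H_1(F_n;\mathbb Q)$. Bridson and Vogtmann ask where precisely the rational homology of $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ stabilizes [BV, Question 29].

**Previous results.** Hatcher and Vogtmann [HV2] proved that $H_i(A_n;\mathbb Q)$ is stable for $n\ge 5(i+1)/4$. Galatius [G] proved that the stable groups vanish for $i>0$. Thus the rational homology of both families vanishes for $0<i\le\frac45n-1$. This is still the range used in the September 2026 computations of Grego, Vítek and Willwacher [GVW], where $H_7(\mathrm{Out}(F_9);\mathbb Q)$ and $H_8(\mathrm{Out}(F_9);\mathbb Q)$ are listed as unknown.

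For $q\ge1$, the groups $H_p(A_n;H^{\otimes q})$ vanish for large $n$ by Djament and Vespa [DV], and for $2p+q\le n-3$ by Randal-Williams [RW]. Ranges of a different kind, uniform in the coefficients, are proved in [MPPR].

**Theorem 1.** *If $0<2p+q<2n$, then*
$$H_p(\mathrm{Aut}(F_n);H^{\otimes q})=H_p(\mathrm{Out}(F_n);H^{\otimes q})=0 .$$
*In particular, $H_i(\mathrm{Aut}(F_n);\mathbb Q)=H_i(\mathrm{Out}(F_n);\mathbb Q)=0$ for $0<i<n$. Moreover, $H_n(\mathrm{Aut}(F_n);\mathbb Q)\to H_n(\mathrm{Out}(F_n);\mathbb Q)$ is an isomorphism.*

The bound $2p+q<2n$ cannot be relaxed for any $n$, because $H^{\otimes 2n}$ has the trivial quotient $(\Lambda^nH)^{\otimes2}$. For trivial coefficients, $n\ge i+1$ is the best stable range of the form $n\ge i+c$, because $H_4(A_4;\mathbb Q)=\mathbb Q$ [HV2]. The statement is false for the index-two subgroup $\mathrm{SOut}(F_n)$ for every even $n\geq4$: Kupers, Miller and Patzt showed that $H_{n-1}(\mathrm{Out}(F_n);\det)\neq0$ for these $n$ (see [GVW, §1]).

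We do not determine the exact threshold in every individual degree. We do obtain it through degree 8.

**Corollary 2.** *Let $1\le i\le 8$ and $n\geq 1$. Then $H_i(\mathrm{Out}(F_n);\mathbb Q)$ is $\mathbb Q$ for $(i,n)=(4,4),(8,6),(8,7)$, and is zero otherwise. The same holds for $\mathrm{Aut}(F_n)$, with one further copy of $\mathbb Q$ at $(7,5)$.*

*Proof.* The computer calculations collected in [GVW, Table 1] cover $\mathrm{Out}(F_n)$ for $n\le8$ and $\mathrm{Aut}(F_n)$ for $n\le7$. Theorem 1 supplies all remaining cases. ∎

**Method.** Our factorizations resemble the central idea of Kaufmann and Ward's Feynman categories [KW], the hereditary condition. A graph operation factors uniquely as a tensor product of operations on its pieces. Consequently, complexes obtained by summing over graphs, such as the Feynman transform [GK, KW], are multiplicative under cutting.

We cut a graph complex for $A_n$ in two ways, proving the required factorizations directly. Cutting at the basepoint reduces Theorem 1 to showing that certain combinations of trees are never cocycles. This step is in the spirit of [GKRW]. Cutting at an internal edge, which is dual to the assembly maps of [CHKV], then gives an induction on the rank. The induction leaves one candidate in each rank, which we exclude by hand.

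The proof uses no computer calculation. Its main inputs are the Degree Theorem below and the vanishing of the stable groups.

## 2. A complex of diagrams

### 2.1 The degree filtration

Graphs are finite and connected, with a base vertex $*$, and all other vertices have valence at least 3. The *degree* of a graph $G$ of rank $n$ is
$$\deg G=\sum_{v\ne *}(\operatorname{val}v-2)=2n-\operatorname{val}(*).$$

Let $K_n$ be the spine of Auter space [HV1, HV2]. It is a contractible, locally finite cube complex on which $A_n$ acts cocompactly with finite stabilizers. A $p$-cube consists of a graph $G$, an identification $\pi_1(G,*)\cong F_n$, and a forest $\Phi\subset G$ with $p$ edges. The cube is oriented by ordering these edges. Its faces arise by deleting an edge from $\Phi$ or by collapsing that edge. The cubes with $\deg G\le k$ form a subcomplex $K_{n,k}$ of dimension at most $k$.

**Degree Theorem** ([HV1]; see also [MZ]). *The complex $K_{n,k}$ is $(k-1)$-connected.*

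We allow separating edges and $\operatorname{val}(*)=1$. This does not affect the homotopy type of $K_{n,k}$, since collapsing all separating edges is a deformation retraction that does not raise degree.

It follows that the chain complex of $(K_{n,k},K_{n,k-1})$ has homology only in its top degree $k$. Call this homology $Z_{n,k}$. The complex consists of projective $\mathbb QA_n$-modules, so it splits and $Z_{n,k}$ is projective. Hence, for every $\mathbb QA_n$-module $M$, the cohomology $H^*(A_n;M)$ is computed by a complex with terms
$$H^k_{A_n}(K_{n,k},K_{n,k-1};M)=\operatorname{Hom}_{A_n}(Z_{n,k},M).\tag{1}$$
These terms are exact functors of $M$. Let $\mathcal C_n(q)$ be this complex for $M=(H^*)^{\otimes q}$. Its cohomology is dual to $H_*(A_n;H^{\otimes q})$.

### 2.2 Generators and relations

Summing over $A_n$ identifies the coinvariants of finitely supported cochains with equivariant cochains. This gives the following description of $\mathcal C_n(q)$, a variant of the forested graph complex of [CV].

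A *diagram* $D$ is a graph $G$ that is trivalent away from $*$, together with a spanning tree whose edges are ordered. Edges of the tree are *solid*, and the others are *dashed*. A *mark* is an element of $H^1(G)$. Thus marks are combinations of oriented edges, modulo two kinds of relations:

- *Reversal:* reversing an edge changes its sign.
- *Kirchhoff:* the edges oriented into a vertex $v\ne*$ sum to zero.

The space $\mathcal C_n(q)$ is spanned by diagrams of rank $n$ with $q$ ordered marks, multilinearly in the marks. Isomorphic marked diagrams are identified, and reordering the solid edges multiplies by the sign of the permutation. There are two further relations, in which the marks are carried along.

**(R1)** Take a graph with an ordered spanning tree, one 4-valent non-base vertex, and all other non-base vertices trivalent. Then the three expansions of that vertex sum to zero. In each, the new edge is solid and is placed first.

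**(R2)** Make one solid edge of a diagram dashed, leaving an ordered forest $\Phi_0$. Then the sum over all ways to complete $\Phi_0$ to a spanning tree, with the added edge placed first, is zero. We call the component of $\Phi_0$ not containing $*$ the *loose component*. It may be a single vertex.

Indeed, diagrams of degree $k$ are the $k$-cubes of the pair in (1). Relations (R1) and (R2) are the coboundaries of its two kinds of $(k-1)$-cubes.

The differential $\delta$ is the sum over unordered pairs of half-edges at $*$. It *joins* the pair at a new vertex, which is connected to $*$ by a new solid edge placed first.

### 2.3 Blocks

Detach all half-edges from $*$ and call them *hairs*. The components of the result are the *blocks*. A loop at $*$ becomes a single edge with two hairs. If a block has $h$ hairs and first Betti number $\ell$, its *loop order*, then it contributes
$$\text{rank } m=h-1+\ell,\qquad \text{degree } 2m-h=m-1+\ell.\tag{2}$$

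One-block diagrams span a subcomplex $\mathcal P_m(q)\subset\mathcal C_m(q)$. Write $\mathcal P_m^\ell(q)$ for its part of loop order $\ell$. The differential raises $\ell$ by one.

The relative chain complex defining $Z_{n,k}$ splits according to the number of blocks. So the one-block complex is defined for any coefficient module, and is exact in that module.

**Theorem 3.** *The map $\delta:\mathcal P^0_m(q)\to\mathcal P^1_m(q)$ is injective if $q=1$ and $m\ge1$, and also if $q=0$ and $m\ge2$.*

### 2.4 Theorem 3 implies Theorem 1

Each relation takes place in one block, and $H^1(G)$ is the direct sum of the contributions of the blocks. Put $\mathcal P(q)=\bigoplus_{m\geq1}\mathcal P_m(q)$. In each positive rank we obtain an isomorphism of graded vector spaces
$$\bigoplus_n\mathcal C_n(q)\;\cong\;\operatorname{Sym}\big(\mathcal P(0)\big)\otimes\bigoplus_{\pi}\bigotimes_{B\in\pi}\mathcal P(|B|).\tag{3}$$
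Here $\pi$ runs over the set partitions of $\{1,\dots,q\}$, and Sym is the graded symmetric algebra. The space $\mathcal P_1(0)$ has as basis the loop $r$ at $*$, because the other diagram of rank one vanishes by (R2).

Stabilization is induced by $G\mapsto G\vee S^1$, which preserves degree. It gives a chain map $s_N:\mathcal C_N(q)\to\mathcal C_{N-1}(q)$. The cochain associated with $D$ evaluates on a cube $D'$ as a sum over isomorphisms $D\cong D'$. An isomorphism $D\cong D''\vee S^1$ consists of a loop of $D$ at $*$, a direction on it, and an isomorphism of the remainder with $D''$. Marks on the removed loop restrict to zero. Hence $s_N=2\,\partial/\partial r$ in terms of (3).

Thus $s_N$ is surjective, and its kernel is spanned by the products with no factor $r$. Filter this kernel by the number of blocks. A term of $\delta$ either acts within one block or merges two blocks. So the associated graded complex is (3), with $r$ omitted and with the tensor product differential.

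By (2), a factor of rank $m$ has cohomology only in degrees at least $m-1$. By Theorem 3, a factor with at most one mark has cohomology only in degrees at least $m$. At most $\lfloor q/2\rfloor$ factors have two or more marks. The Künneth formula gives
$$H^i(\ker s_N)=0\quad\text{for } i<N-\lfloor q/2\rfloor .$$

The inequality $2p+q<2n$ is equivalent to $p<n-\lfloor q/2\rfloor$. When it holds, $s_N$ is an isomorphism on $H^p$ for every $N>n$. So $H_p(A_n;H^{\otimes q})$ equals its stable value. For $(p,q)\neq(0,0)$ this value is zero, by [G] if $q=0$ and by [DV] or [RW] if $q\geq1$.

We have $\mathrm{Out}(F_1)=A_1$. For $n\ge2$, the extension $F_n\to A_n\to O_n=\mathrm{Out}(F_n)$ gives an exact sequence
$$H_{p-1}(O_n;H^{\otimes (q+1)})\to H_p(A_n;H^{\otimes q})\to H_p(O_n;H^{\otimes q})\to H_{p-2}(O_n;H^{\otimes (q+1)}).$$
The vanishing for $O_n$ follows by induction on $p$. For $(p,q)=(n,0)$ both outer terms then vanish, which proves the last assertion of Theorem 1. ∎

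The rest of the paper proves Theorem 3.

## 3. Cutting edges

### 3.1 Legs are equivalent to marks

Cutting a dashed edge produces *legs*. A leg is a dashed edge from a non-base vertex to a labelled free end. Spanning trees ignore the free ends, and (R2) never makes a leg solid. A leg represents zero in $H^1$. All other definitions are unchanged.

Let $D$ be a one-block diagram of positive rank, possibly with legs and marks. Let $e$ be an oriented edge of $D$, oriented away from its free end if it is a leg. Define $\iota(D,e)$ by subdividing $e$ at a new vertex $w$ and attaching a new leg there. The first half of $e$ keeps the type of $e$, and its position in the order if it is solid. The second half is solid and is placed first.

**Lemma 4.** *The map $\iota$ is an isomorphism from the space of such diagrams with one additional mark to the space with one additional leg. It preserves hairs and loop order, and anticommutes with $\delta$. It is also an isomorphism when the hairs are labelled.*

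*Proof.* If $e$ is solid, reversing it interchanges two solid edges, and so changes the sign of $\iota(D,e)$. Up to this reversal, each diagram with the additional leg arises from exactly one pair $(D,e)$. The relations in the target are of three kinds.

1. Relation (R2) with loose component $\{w\}$ is the reversal relation for a dashed edge $e$. If $e$ is a leg, it says that $\iota(D,e)=0$.
2. Relation (R1) at a 4-valent vertex carrying the new leg is the Kirchhoff relation at the corresponding vertex of $D$.
3. In every other relation, $w$ is trivalent and meets an edge of the given forest. Erase the leg and contract that edge. This exhibits the relation, up to sign, as the image under $\iota(-,e)$ of a relation (R1) or (R2). Conversely, every such image is a relation of this kind.

So generators and relations correspond. The maps $\delta\iota$ and $\iota\delta$ create the same two solid edges in opposite orders. ∎

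We call the inverse of $\iota$ *smoothing*. To compute it, index each solid edge by its endpoint farther from $*$ in the spanning tree. The order on solid edges then becomes an order on trivalent vertices. Move the vertex $w$ of the leg to the front, recording the sign. Then erase the leg and suppress $w$. Mark the resulting edge, oriented in the direction in which the solid path from $w$ to $*$ ran.

### 3.2 Bridges

A *bridge* of a one-block diagram is a dashed edge that does not meet $*$ and whose removal disconnects the block.

Let $\mathcal Q_m(q)$ be spanned by one-block diagrams of rank $m$ with $q$ marks and a distinguished oriented bridge. Impose (R1) and (R2), omitting the terms in which the distinguished bridge becomes solid. The differential joins only pairs of hairs on the same side of that bridge. Summing over all oriented bridges defines
$$\kappa:\mathcal P_m(q)\to\mathcal Q_m(q).$$

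This map is well defined. In (R1) the three terms have the same bridges. In (R2), collecting the terms with a given distinguished bridge gives a relation of $\mathcal Q_m(q)$.

It is also a chain map. Joining two hairs creates a cycle containing both of them. Hence the bridges of the result are exactly the old bridges that do not separate those two hairs.

**Lemma 5.** *Up to the signs of differentials, there are an isomorphism and a short exact sequence of complexes graded by loop order,*
$$\mathcal Q_m(0)\cong\bigoplus\mathcal P_a(1)\otimes\mathcal P_b(1),$$
$$0\to\mathcal Q_m(0)\to\mathcal Q_m(1)\to\bigoplus\Big(\mathcal P_a(2)\otimes\mathcal P_b(1)\ \oplus\ \mathcal P_a(1)\otimes\mathcal P_b(2)\Big)\to0 .$$
*The sums run over $a,b\ge1$ with $a+b=m-1$.*

*Proof.* Cutting the distinguished bridge gives two one-block diagrams with one leg each. Their ranks $a,b$ are positive and satisfy $a+b=m-1$.

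For a representation $N$ of $A_a\times A_b$, let $\mathcal P_{a,b}(N)$ be the complex of pairs of one-block diagrams with coefficients in $N$, modulo (R1) and (R2) in each factor. Its terms are natural summands of the spaces $\operatorname{Hom}_{A_a\times A_b}(Z_{a,k}\otimes Z_{b,l},N)$, summed over $k,l$. So it is exact in $N$.

Let $G_1,G_2$ be graphs of ranks $a,b$. For $x\in G_1$ and $y\in G_2$, form $G_{xy}$ from $G_1\vee G_2$ by adding an edge from $x$ to $y$. The spaces $H^1(G_{xy})$ form a local system $E$ on $G_1\times G_2$. It is an extension of constant systems
$$0\to\mathbb Q\to E\to H^1(G_1)\oplus H^1(G_2)\to0,\tag{4}$$
where $\mathbb Q$ is spanned by the new edge. For each of these three systems $L$, put
$$N(L)=H^2\big((G_1,*)\times(G_2,*);L\big).$$
This is invariant under based homotopy equivalences, so it is a representation of $A_a\times A_b$. When $G_1,G_2$ are roses, all relative cells have dimension two. Hence applying $N$ to (4) gives an exact sequence. For constant $L$ we have $N(L)=H^1(G_1)\otimes H^1(G_2)\otimes L$.

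For arbitrary $G_1,G_2$, the space $N(L)$ is generated by pairs of oriented edges with a coefficient in $L$, modulo reversal and Kirchhoff relations in each factor. Apply the matching of generators and relations from Lemma 4 at both ends of the bridge, carrying the coefficient along. This gives
$$\mathcal Q_m(0)\cong\bigoplus\mathcal P_{a,b}(N(\mathbb Q)),\qquad \mathcal Q_m(1)\cong\bigoplus\mathcal P_{a,b}(N(E)).$$
The lemma follows by exactness. ∎

## 4. Trees

For a finite set $I$ with $|I|\ge2$, let $T(I)$ be the space of unmarked one-block diagrams of loop order zero with hairs labelled by $I$. Let $\lambda_i$ be the class of hair $i$, oriented away from $*$. For every such diagram, $H^1(G)$ is
$$V_I=\langle\lambda_i: i\in I\rangle\Big/\Big\langle\sum_i\lambda_i\Big\rangle .$$
Therefore, for $|I|=m+1$,
$$\mathcal P_m^0(q)=\big(T(I)\otimes V_I^{\otimes q}\big)_{\mathfrak S_I}.\tag{5}$$

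Let $W(J)$ be the analogous space of trees with hairs $J$ and one leg. If $|J|=1$, let it be one-dimensional, spanned by a single dashed edge. If $|J|\ge2$, then $W(J)\cong T(J)\otimes V_J$ by Lemma 4.

For nonempty $J\subset I$ with $|I\setminus J|\ge2$, define
$$\kappa_J:T(I)\to W(I\setminus J)\otimes W(J)$$
by cutting the dashed edge that separates $J$ from $I\setminus J$. The result is zero if there is no such edge. This is well defined for the same reason as $\kappa$.

Call a tree *simple* if it has no bridge. For $|I|\ge3$ this means that all internal edges and exactly one hair are solid. Let $S(I)\subset T(I)$ be the span of the simple trees.

**Lemma 6.**

*(a) The common kernel of the maps $\kappa_J$ with $|J|\ge2$ and $|I\setminus J|\geq2$ is $S(I)$.*

*(b) All relations among simple trees follow from the relations (R1) among them and the relations (R2) obtained by making the solid hair dashed.*

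*Proof.* Fix $0\in I$, and choose a basis of each $W(J)$ consisting of diagrams. A *comb* is a tree of the following form. Hair $0$ is dashed, and a solid path runs from its vertex to a solid hair $j$. At each vertex of this path a chosen basis diagram is attached by its leg. We call these basis diagrams the *teeth*, and the set of hairs of a tooth its *support*. For $|I|=2$ the single edge is the only comb. Fix an order on the solid edges of each comb.

*Combs span $T(I)$.* Let $|I|\ge3$. If hair $0$ is solid, (R2) rewrites the tree in terms of trees where it is dashed. Consider then the solid path from the vertex of hair $0$ to a solid hair. We use downward induction on its length.

If a branch is attached to the path by a solid edge, (R1) at that edge rewrites the tree in terms of trees with longer paths. So suppose that all branches are attached by dashed edges. A relation of $W(J)$, applied inside a branch, is a relation of $T(I)$ up to at most one extra term. In that term the attaching edge is solid, so it is again a combination of trees with longer paths. Modulo such trees, we may therefore expand each branch in the chosen basis. This proves spanning.

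For a simple tree, this procedure uses only the relations listed in (b), and it produces only combs whose teeth are single hairs.

*Combs are independent.* For $|I|=2$ there are no relations. For $|I|\geq3$ we prove the following statement by induction on $|I|$.

> Let $t$ be a nonzero formal combination of combs. Let $J$ have maximal size among the supports of teeth occurring in $t$. Then $\kappa_J(t)\neq0$.

Note that $0\notin J$ and $|J|\le|I|-2$. By maximality, $\kappa_J$ kills every comb in $t$ that has no tooth with support $J$. Suppose a comb has such a tooth $b$. After smoothing, its image is
$$\pm\,c'\otimes\mu\otimes b\in T(I\setminus J)\otimes V_{I\setminus J}\otimes W(J).$$
Here $c'$ is the comb with $b$ removed, and $\mu$ is the class of the edge of $c'$ on which $b$ stood.

The combs $c'$ are independent by induction, and the teeth $b$ are independent by choice. For fixed $c'$, the possible $\mu$ are the edges of the path from hair $0$ to hair $j$. Their classes are $\sum_{i\in U}\lambda_i$, where $U$ runs through a strictly increasing chain of nonempty sets not containing $j$. These classes are independent. So no cancellation occurs, and the statement follows.

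Thus combs form a basis of $T(I)$. The statement also shows that an element of the common kernel in (a) involves only combs whose teeth are single hairs, and these are simple. The reverse inclusion is clear. Finally, the relations in (b) reduce every simple tree to these independent combs, which proves (b). ∎

The comb basis was suggested by Chapoton's theorem that free pre-Lie algebras are free as Lie algebras [C].

For $j\geq2$, let $C_j$ be the following simple tree with hairs $0,1,\dots,j$. A solid path starts with hair $0$ and passes through vertices $v_1,\dots,v_{j-1}$, ordered in this way. The dashed hair $i$ is attached at $v_i$ for $1\le i<j$, and the dashed hair $j$ is attached at $v_{j-1}$. Let $C_1$ be the single edge.

**Lemma 7.** *Let $I=\{0,\dots,j\}$. There is an $\mathfrak S_I$-equivariant linear map $f$ from $S(I)$ to the multilinear part of the free Lie superalgebra on odd generators $x_0,\dots,x_j$ such that*
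$$f(C_j)=[x_0,[x_1,\dots,[x_{j-1},x_j]\dots]].$$

*Proof.* The case $j=1$ is clear. In general, we use the standard presentation of the target by rooted trivalent trees with leaves $I$ and ordered internal edges, modulo the sign rule and (R1). Relation (R1) is the Jacobi identity (compare [CV]).

Let $c$ be an unrooted trivalent tree with leaves $I$ and ordered internal edges. Let $c_i$ be the simple tree obtained by making hair $i$ solid and placing it first. Define $f(c_i)=\iota(c,\lambda_i)$, regarding the new leg as the root.

This respects (R1). By Lemma 6(b), it remains to check the relation $\sum_ic_i=0$. As in Lemma 4, $\iota(c,-)$ satisfies the Kirchhoff relation at each vertex and the reversal relation on internal edges. Summing the Kirchhoff relations over all vertices gives $\sum_i\iota(c,\lambda_i)=0$, as required. ∎

## 5. The remaining candidate

**Lemma 8.** *For $m\ge2$, the element $w_m=C_m\otimes\lambda_m\in\mathcal P^0_m(1)$ satisfies $\delta w_m\ne0$.*

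*Proof.* Put $j=m-1$ and $I=\{0,\dots,j\}$.

**Step 1: a detecting map.** We define
$$\Psi:\mathcal P^1_m(1)\to\big(T(I)\otimes\operatorname{Sym}^2V_I\big)_{\mathfrak S_I}.$$
A block of loop order one contains a unique cycle. Orient it and call it $\gamma$. For each dashed edge of $\gamma$, cut that edge, smooth the leg at its tail, and then smooth the leg at its head. Multiply the two new marks. Sum over the dashed edges of $\gamma$, and multiply by the value of the original mark on $\gamma$.

Reversing $\gamma$ changes the sign of that value. It also interchanges the two smoothed vertices, which gives a second sign. So the result does not depend on the orientation. Cutting respects (R1) and (R2) by the argument given for $\kappa$, and smoothing is well defined by Lemma 4. Thus $\Psi$ is well defined.

**Step 2: computing $\Psi(\delta w_m)$.** The vertices of $C_m$ are $v_1,\dots,v_j$. Call its marked hair $y$. A term of $\delta w_m$ contributes only if $y$ is one of the joined hairs, since otherwise the mark vanishes on $\gamma$.

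So join $y$ to hair $i$, where $0\le i\le j$, at a new vertex $v_0$. The vertices are now ordered $v_0,v_1,\dots,v_j$. Orient $\gamma$ along $y$ from $v_0$ to $v_j$, so that the mark has value 1. The dashed edges of $\gamma$ are $y$ and, if $i\ge1$, the former hair $i$. Either cut gives $C_j$ after smoothing and numbering the hairs in order along the path.

- *Cutting $y$.* The tail is $v_0$ and the head is $v_j$. Moving them to the front has sign $(-1)^{j-1}$. The new marks are $-\lambda_i$ and $\lambda_j$. These terms sum to zero, since $\sum_{i=0}^j\lambda_i=0$.
- *Cutting the former hair $i\ge1$.* The tail is $v_i$ and the head is $v_0$. Moving them to the front has sign $(-1)^i$. The new marks are $\lambda_i+\dots+\lambda_j$ and $-\lambda_j$.

Consequently
$$\Psi(\delta w_m)=C_j\otimes\sum_{i=1}^j(-1)^{i-1}(\lambda_i+\dots+\lambda_j)\lambda_j=C_j\otimes\sum_{i\text{ odd}}\lambda_i\lambda_j .$$
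Using $\sum_i\lambda_i=0$ once more when $j$ is odd, we obtain
$$\Psi(\delta w_m)=\pm\,C_j\otimes\sum_{k=0}^{\lfloor (j-1)/2\rfloor}\lambda_{j-1-2k}\,\lambda_j.\tag{6}$$

**Step 3: the element (6) is nonzero.** Taking coinvariants is exact, so it suffices to show that (6) is nonzero in $(S(I)\otimes\operatorname{Sym}^2V_I)_{\mathfrak S_I}$.

Let $\mathfrak L$ be the free Lie superalgebra on odd generators $x,x',x''$. Let $\partial$ be the even derivation with $\partial x=x'$, $\partial x'=x''$ and $\partial x''=0$.

Take $t\in S(I)$ and a monomial of degree at most two in formal variables $\lambda_i$. In $f(t)$, replace each $x_i$ by $x$, $x'$ or $x''$, according as the exponent of $\lambda_i$ is $0$, $1$ or $2$. This substitution is $\mathfrak S_I$-invariant, and it turns multiplication by $\sum_i\lambda_i$ into $\partial$. Every Lie word in $j$ letters $x$ and one letter $x'$ is a multiple of $\operatorname{ad}_x^jx'$. We therefore obtain a linear map
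$$\big(S(I)\otimes\operatorname{Sym}^2V_I\big)_{\mathfrak S_I}\to\mathfrak L\big/\,\mathbb Q\,\partial(\operatorname{ad}_x^jx').$$
Up to sign, it sends (6) to
$$Y=\sum_{k=0}^{\lfloor (j-1)/2\rfloor}\operatorname{ad}_x^{\,j-1-2k}\big[x',\operatorname{ad}_x^{2k}x'\big].$$

Expand in the free associative algebra. The word $x^{j-1}x'x'$ has coefficient 2 in the summand $k=0$, and coefficient 1 in every other summand. So $Y\ne0$. Moreover, $Y$ does not involve $x''$, whereas $\partial(\operatorname{ad}_x^jx')$ contains the word $x^jx''$ with coefficient 1. Hence $Y$ is nonzero in the quotient. ∎

## 6. Proof of Theorem 3

We use induction on $m$. For $m=1$ we have $\mathcal P_1^0(1)=0$, since flipping the loop negates the mark.

Let $m\ge2$ and $q\in\{0,1\}$, and let $z\in\mathcal P^0_m(q)$ satisfy $\delta z=0$. Then $\kappa z$ is a cocycle of loop order zero in $\mathcal Q_m(q)$.

Every tensor product in Lemma 5 has a factor $\mathcal P_a(1)$ with $a<m$. By induction, this factor has no cohomology in loop order zero. Loop orders are nonnegative, so the same holds for each tensor product, and hence for $\mathcal Q_m(q)$. There are no coboundaries in loop order zero, so $\kappa z=0$.

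Under (5), the map $\kappa$ is obtained from the maps $\kappa_J$ of Lemma 6(a) by tensoring with $V_I^{\otimes q}$ and taking coinvariants. Both operations are exact. Therefore
$$z\in\big(S(I)\otimes V_I^{\otimes q}\big)_{\mathfrak S_I},\qquad |I|=m+1.$$

Choose any dashed hair of a simple tree. Applying (R1) at the branches of the path from the solid hair to the chosen hair lengthens that path. Repeating this rewrites the tree as a combination of relabellings of $C_m$, with the chosen hair in position $m$.

*Case $q=1$.* The classes of the dashed hairs of a simple tree span $V_I$. So $z$ is a multiple of $w_m$, and Lemma 8 gives $z=0$.

*Case $q=0$.* Here $z$ is a multiple of the unlabelled tree $C_m$. For $m=2$, relation (R2) gives $3C_2=0$. For $m\ge3$, relation (R1) at the edge $v_{m-2}v_{m-1}$ has three isomorphic terms and gives $3C_m=0$. So $z=0$.

This proves Theorem 3, and with it Theorem 1. ∎
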